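\documentclass[a4paper,12pt]{amsart}
\usepackage{fullpage,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\dbar}{\bar\partial}
\begin{document}

\title[Transparent connections]{Transparent connections on projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
The connections with trivial holonomy around every closed geodesic of a real,
complex, quaternionic, or octonionic projective space are classified by
algebraic sheaves on the space of complex geodesics. They are shown to be
exactly the connections whose coupled Killing tensors span the bundle.
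\end{abstract}
\maketitle

\section{Introduction}
A smooth connection $\nabla$ on a complex vector bundle $E$ over a Riemannian
manifold is called \emph{transparent} if parallel transport around each closed
geodesic is the identity. These are the connections that the non-Abelian X-ray
transform cannot tell apart from the trivial one, and the problem is to find
them all, up to gauge equivalence. We do not assume that $\nabla$ is unitary.

On the round $S^2$ and $\RP_2$ the problem was solved by Mason. His result is
reported in the introduction to~\cite{P}, and the method is that
of~\cite{LM,M}. Such connections had appeared earlier in soliton
theory~\cite{A,W} and in tomography~\cite{N}. For $\RP_2$ the classification
may be put as follows.
\begin{thm}\label{plane}
Transparent connections on $\RP_2$ correspond to holomorphic vector bundles on
the dual complex projective plane that are trivial on every line defined
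over~$\R$.
\end{thm}
Negatively curved surfaces were treated by Paternain~\cite{P}. On projective
spaces of higher dimension the problem for line bundles is linear, and its
solution follows from the work of Michel and of Gasqui and Goldschmidt on
$1$-forms~\cite{EG,GG,Mi}. For bundles of higher rank no classification seems
to have been known. We shall give one for
$$M=\RP_n,\enskip\CP_n,\enskip\mathbb{HP}_n\quad(n\geq2)
\qquad\mbox{and}\qquad M=\mathbb{OP}_2,$$
that is, for all compact rank one symmetric spaces of dimension at least two
other than the spheres. The metric is scaled so that geodesics close up at
length~$\pi$.

To state the result, write $M=G/K$, where $G$ is the identity component of the
isometry group, and let $M_\C=G_\C/K_\C$ be its complexification. Each
$x\in M_\C$ gives a Cartan decomposition $\g_\C=\mathfrak{k}_x\oplus\m_x$ and
an identification $T_xM_\C=\m_x$. Under this identification the velocity of a
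geodesic is a constant element of~$\g_\C$. Call $v\in\m_x$ \emph{regular} if
its centraliser in $\m_x$ is~$\C v$. Let $\cP\subset\mathbb{P}(TM_\C)$ be the
set of regular directions. Its complement has codimension at least two in each
fibre. The map $\cP\to\mathbb{P}(\g_\C)$ lifts to the normalisation $\bar Y$ of
the closure of its image, and we write
$$\mu:\cP\to Y\subset\bar Y$$
for the lift and its image. We shall see that $Y$ is a smooth variety whose
points are the regular complex geodesics. Those through $x$ form the subvariety
$Y_x=\mu(\cP_x)\cong\cP_x$.

For $\RP_n$, the space $Y$ is the Grassmannian of lines in $\CP_n$, up to a
subset of codimension three. For $\CP_n$ it is the projectivised space of
trace-free $(n+1)\times(n+1)$ matrices of rank two with non-zero square.

\begin{thm}\label{main}
The category of transparent connections on $M$, with parallel homomorphisms, is
equivalent to the category of reflexive coherent algebraic sheaves $\cF$ on $Y$
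that, for every $x\in M$, are locally free along $Y_x$ and trivial on~$Y_x$.
Under this equivalence $E_x=H^0(Y_x,\cF)$, and the fibre of $\cF$ at a real
geodesic is the space of parallel sections of $E$ along it.
\end{thm}
The main point is that a connection assumed only to be smooth turns out to be
algebraic. This has a consequence that makes no mention of~$Y$. An
\emph{$E$-valued Killing tensor} of rank $m$ is a section $\sigma$ of
$\bigodot^m\!\Lambda^1\otimes E$ with $\nabla_{(a}\sigma_{b\cdots c)}=0$, where
$\nabla$ is coupled to the Levi-Civita connection. Equivalently,
$\sigma(\dot\gamma,\dots,\dot\gamma)$ is parallel along each geodesic~$\gamma$.
\begin{thm}\label{span}
A connection on $M$ is transparent if and only if there is an $m$ such that,
for all $x\in M$ and $0\ne v\in T_xM$,
$$E_x=\{\sigma(v,\dots,v)\mid\sigma\mbox{ is an $E$-valued Killing tensor of
rank }m\}.$$
\end{thm}
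This is a counterpart of the finite degree theorems known in negative
curvature~\cite{GPSU,P}. It is false on every sphere $S^n$ with $n\geq2$, as we
show in~\S\ref{examples}. There we also give non-flat transparent connections
on each~$M$.

In \S\ref{real} we attach to a transparent connection a non-negative integer,
its \emph{charge}. By the \emph{radial gauge} at $p\in M$ we mean the
trivialisation of $E$ by parallel transport from $p$, over the affine chart
centred at~$p$.
\begin{cor}\label{finite}
In any radial gauge a transparent connection has rational coefficients. It is
determined up to gauge by its restriction to any non-empty open set. For a
unitary connection, the degrees of the coefficients are bounded in terms
of~$M$, the rank, the charge, and the supremum norm of the curvature. On
$\RP_n$ they are bounded in terms of $n$, the rank, and the charge alone,
whether or not $\nabla$ is unitary.
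\end{cor}

The idea of restricting to totally geodesic real planes comes from the linear
theory~\cite{EG}, where it is attributed to Demailly. The difficulty here is
that most geodesic triangles in $\CP_2$ lie in no such plane. We overcome it
in \S\ref{complex} by lifting to $\RP_5$ and using the symplectic geometry
of~$\R^6$.

\section{The real projective plane}\label{real}
Let $\nabla$ be a transparent connection of rank $r$ on~$\RP_2$. Transport from
$y$ to $x$ along either segment of a line joining them gives the same map
$P(x,y):E_y\to E_x$. It is smooth in $(x,y)$, and
\begin{equation}\label{collinear}
P(x,y)P(y,z)=P(x,z)\quad\mbox{for collinear }x,y,z.
\end{equation}
Let $Z$ be the dual complex projective plane and $Z_\R$ its real locus. Each
$x\in\RP_2$ defines a line $L_x\subset Z$, and each $\zeta\notin Z_\R$ lies on
$L_x$ for exactly one real point $x=x(\zeta)$. The following construction is
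Mason's (cf.~\cite{M}). We include a proof, which does not need unitarity.
\begin{prop}\label{bundle}
There is a holomorphic bundle $F$ on $Z$ whose fibre at $\zeta\in Z_\R$ is the
space of parallel sections of $E$ along~$\zeta$. It has holomorphic
trivialisations $F|_{L_x}=L_x\times E_x$, given at real points by evaluation
at~$x$.
\end{prop}
\begin{proof}
Over $Z\setminus Z_\R$, let $F$ be the pull-back of $E$ by
$\zeta\mapsto x(\zeta)$. The fibres of this map are complex curves, so its
derivative has rank at most one on~$T^{0,1}$. The pulled-back curvature
therefore has no $(0,2)$ part, and $F$ is holomorphic.

Near a real point use affine coordinates $\zeta=\zeta'+i\zeta''$, with
$\zeta',\zeta''\in\R^2$. The real line $\zeta'$ passes through~$x(\zeta)$.
Choose a parallel frame of $E$ along each line $\zeta'$, depending smoothly
on~$\zeta'$, and evaluate it at~$x(\zeta)$. This gives a frame of $F$ that also
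makes sense at real points. Two such frames are continuously related, because
$x(\zeta)$ can accumulate only on the line $\zeta_0$ as
$\zeta\to\zeta_0\in Z_\R$. Thus $F$ is a topological bundle on~$Z$.

Our frame is pulled back from a smooth frame on the flag manifold
$\{(\zeta',x)\mid x\in\zeta'\}$. There the connection form vanishes on the
compact fibres $\zeta'=\mbox{constant}$, so it is a combination of $d\zeta'_1$
and $d\zeta'_2$ with locally bounded coefficients. Hence the $(0,1)$ part
$\theta$ of the connection form of $F$ is bounded. The equation
$\dbar\theta+\theta\wedge\theta=0$ holds off~$Z_\R$. Since $Z_\R$ has
codimension two, a cut-off function at distance $\epsilon$ from it has gradient
of $L^1$ norm $O(\epsilon)$. So the equation holds everywhere in the sense of
distributions.

After a dilation, $\theta$ is as small as we like on the unit ball in~$\C^2$.
On this ball there are linear operators $S$, bounded in $L^\infty$, with
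$\dbar S\phi=\phi$ for all bounded $\dbar$-closed $(0,1)$- and
$(0,2)$-forms~$\phi$~\cite{O}. Consider the equation
$$g=1-S\bigl(\theta g-S\dbar(\theta g)\bigr)$$
in the Banach space of matrix functions with $g$ and $\dbar g$ bounded. Such
functions are continuous, and they satisfy
$\dbar(\theta g)=-\theta\wedge\psi$, where $\psi=\dbar g+\theta g$. The right
hand side is therefore a contraction, and there is a solution close to~$1$.
Applying $\dbar$ to the equation gives $\psi=-S(\theta\wedge\psi)$,
whence~$\psi=0$.

We have found continuous frames that are holomorphic off~$Z_\R$. Their
transition functions are holomorphic across $Z_\R$ by the same cut-off
argument. Finally, an element of $E_x$ defines a continuous section of
$F|_{L_x}$. It is holomorphic off the real circle and hence everywhere.
\end{proof}

The \emph{charge} of $\nabla$ is $k=c_2(F)$.
\begin{prop}\label{monad}
The charge is non-negative. For fixed $x$ and~$z$, the function
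$$y\mapsto P(x,y)P(y,z)$$
is a matrix of homogeneous polynomials of degree $k$ divided by a scalar one.
If $k=0$, then $\nabla$ is flat.
\end{prop}
\begin{proof}
We use the monad description of a bundle on $Z$ that is trivial on some
line~\cite{D,OSS}. It says that $k\geq0$ and that
$F_\zeta=\ker\beta(\zeta)/\operatorname{im}\alpha(\zeta)$ for a complex
$$\C^k\xrightarrow{\,\alpha(\zeta)\,}\C^{2k+r}
\xrightarrow{\,\beta(\zeta)\,}\C^k$$
depending linearly on~$\zeta$. Moreover, $F$ is trivial on the line joining
$\zeta$ and $\eta$ if and only if
$D=\beta(\zeta)\alpha(\eta)=-\beta(\eta)\alpha(\zeta)$ is invertible.

Take this line to be $L_y$, so that $D$ is linear in $y=\zeta\wedge\eta$. Then
$$\pi_y=1+\alpha(\zeta)D^{-1}\beta(\eta)-\alpha(\eta)D^{-1}\beta(\zeta)$$
is the projection onto $\ker\beta(\zeta)\cap\ker\beta(\eta)$ along
$\operatorname{im}\alpha(\zeta)+\operatorname{im}\alpha(\eta)$. Its image is
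$H^0(L_y,F)=E_y$, and $(\det D)\pi_y$ is a polynomial of degree $k$ in~$y$. Now
let $\zeta$ be a real line through $y$ and~$z$. For $e\in E_z$ we have
$\beta(\zeta)e=0$, so $\pi_ye$ and $e$ define the same element of~$F_\zeta$.
This says that $P(y,z)=\pi_y|_{E_z}$. Hence $P(x,y)P(y,z)=\pi_x\pi_y|_{E_z}$,
as required. If $k=0$, then $\pi_y=1$ and all triangles have trivial holonomy.
\end{proof}

A \emph{real plane} in $M$ is the image of the standard $\RP_2\subset M$ under
an element of~$G$. When $M\neq\RP_n$, a \emph{complex plane} is likewise an
image of the standard~$\CP_2$. Both are totally geodesic with geodesics of
length~$\pi$, so a transparent connection on $M$ restricts to a transparent
connection on each. The frames constructed in Proposition~\ref{bundle} depend
continuously on the real plane, and $G$ is connected. So all real planes have
the same charge~$k$, which we call the charge of $\nabla$ on~$M$.

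\section{Rational functions}\label{rational}
A \emph{box} is a product of open intervals, possibly infinite. A continuous
function $f$ on a box is \emph{rational of degree at most $d$} if $qf=p$ for
complex polynomials $p$ and $q\neq0$ of degree at most~$d$. For matrices this
is meant entry by entry.

Two remarks will be used often. First, the condition passes to continuous
pointwise limits, as one sees by normalising $(p,q)$ and taking a convergent
subsequence. In particular, it survives fixing some of the variables, even
where $q$ vanishes. Secondly, a smooth rational function is \emph{regular}, in
the sense that near each point it has a non-vanishing denominator. Indeed, $q$
divides $p$ in the ring of formal power series at that point, and hence in the
local ring.

In Lemmas~\ref{derivative}--\ref{heisenberg}, all functions are smooth and the
degree in each conclusion is bounded in terms of the number of variables and
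the degrees in the hypotheses.
\begin{lemma}\label{derivative}
If $f(s,t)$ is rational in $t$ of degree at most $d$ for each~$s$, then
$\partial f/\partial s_i$ is rational in $t$ of degree at most $2d$ for
each~$s$.
\end{lemma}
\begin{proof} This is true of the difference quotients.\end{proof}

\begin{lemma}\label{pade}
Let $t$ range over an interval containing~$0$. Suppose that $f(s,t)$ is
rational in $t$ of degree at most $d$ for each~$s$, and that
$\partial_t^jf(s,0)$ is rational in $s$ for $j\leq2d$. Then $f$ is rational.
\end{lemma}
\begin{proof}
We seek polynomials $p$ and $q$ of degree at most $d$ in $t$ with
$qf-p=O(t^{2d+1})$. These are $2d+1$ linear equations in $2d+2$ unknowns over
the field~$\C(s)$. Cramer's rule gives a non-zero solution that is polynomial
in $s$ of bounded degree, and necessarily $q\neq0$. For fixed $s$ write
$q_sf=p_s$. Then $q_s(qf-p)=qp_s-pq_s$ has degree at most $2d$ in $t$ and is
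$O(t^{2d+1})$. Hence $qf=p$.
\end{proof}
This has two classical consequences (cf.~\cite{BM}). A smooth function on a box
is rational, of bounded degree, in either of the following cases.
\begin{itemize}
\item[(a)] It is rational of degree at most $d$ in each variable separately.
\item[(b)] The box is centred at the origin and the function is rational of
degree at most $d$ on each line through the origin.
\end{itemize}
For (a), use Lemmas~\ref{derivative} and~\ref{pade} and induct on the number of
variables. For (b), apply Lemma~\ref{pade} to $f(ts)$, whose Taylor
coefficients in $t$ are polynomials in~$s$, and let $t\to1$.

\begin{lemma}\label{heisenberg}
Suppose that $f(u,w,z)$, defined on $\R^3$, is rational of degree at most $d$
along each integral line of $X_1=\partial_u$ and of
$X_2=\partial_w+u\partial_z$. Then $f$ is rational.
\end{lemma}
\begin{proof}
In the coordinates $(u,w,z')$, where $z'=z-uw$, we have $X_2=\partial_w$ and
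$X_1=\partial_u-w\partial_{z'}$. By Lemma~\ref{derivative}, the functions
$X_1^jf$ with $j\leq2d$ are rational of bounded degree along the lines
of~$X_2$. Lemma~\ref{pade} now shows that
$$(s,t)\mapsto f(u_0+t,\,s,\,z_0+u_0s)$$
is rational of bounded degree for all $u_0$ and~$z_0$. Take $u_0=0$ and
$u_0=1$. We see that, for each fixed~$u$, the function $f$ is rational of
bounded degree along two families of parallel lines in the $(w,z)$-plane. It
is also rational in~$u$, so (a) applies.
\end{proof}
Carrying jets along one family of curves and summing them along another is an
idea borrowed from the algebraicity theorems of CR geometry~\cite{BER,SS}.

\begin{lemma}\label{circle}
Let $f$ be a smooth map from the unit circle in $\C$ to $\mathrm{GL}(r,\C)$.
Suppose that $S_\omega(\lambda)=f(\lambda)^{-1}f(\omega\lambda)$ is a rational
function of $\lambda$ of degree at most $d$ whenever $|\omega|=1$. Then $f$ is
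rational, of degree bounded in terms of $r$, $d$, and $\sup\|f^{-1}f'\|$.
\end{lemma}
\begin{proof}
Differentiating at $\omega=1$ shows, as in Lemma~\ref{derivative}, that
$\Phi=\lambda f^{-1}f'$ is rational of degree at most~$2d$. Let $\Sigma$ be its
set of poles in~$\C^*$. The equation $\lambda f'=f\Phi$ continues $f$
holomorphically to an annulus about the circle.

Choose $\omega$ with $\omega\Sigma\cap\Sigma=\emptyset$, and suppose that $f$
is meromorphic on some such annulus. Near a boundary point outside $\Sigma$ it
extends holomorphically and invertibly, by the differential equation. Near a
boundary point in $\Sigma$ it extends meromorphically, because
$f(\lambda)=f(\omega\lambda)S_\omega(\lambda)^{-1}$. So $f$ is meromorphic
on~$\C^*$. The poles of $f^{\pm1}$ lie in $\Sigma$, and the same formula bounds
their orders. There is therefore a polynomial $q$ of bounded degree for which
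$g=qf$ and $qf^{-1}$ are holomorphic on~$\C^*$.

For every $\omega$ on the circle,
$$q(\lambda)f(\lambda)^{-1}g(\omega\lambda)
=q(\lambda)q(\omega\lambda)S_\omega(\lambda)$$
is holomorphic on $\C^*$ and rational of bounded degree. It is thus a Laurent
polynomial with exponents in a fixed range. Write $g=\sum g_j\lambda^j$ and
take Fourier coefficients in~$\omega$. For $\xi\neq0$ in the image of $g_j$, we
find that
$$f^{-1}\xi=\lambda^{-j}L/q,$$
where $L$ is a vector of Laurent polynomials with exponents in that range. The
images of the $g_j$ span~$\C^r$, so $f$ is rational.

It remains to bound~$j$. From $\lambda(f^{-1}\xi)'=-\Phi f^{-1}\xi$ we obtain
$$|j|\leq\|\Phi\|+|L'|/|L|+|q'|/|q|$$
on the circle. Normalise the coefficients of $L$ and of $q$ to have norm one.
By compactness, the maximum of $|L||q|$ on the circle is bounded below. At a
point where it is attained, the last two terms are bounded.
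\end{proof}

\section{The complex projective plane}\label{complex}
Let $\nabla$ be transparent on~$\CP_2$. Regard $\RP_5$ as the space of real
lines in $\C^3$, and pull $E$ back by the Hopf map $h:\RP_5\to\CP_2$. Let
$\Omega$ be the imaginary part of the Hermitian form. In this section the
symbol $\perp$ and the word `isotropic' refer to~$\Omega$.

The map $h$ takes isotropic lines bijectively to closed geodesics and isotropic
planes bijectively to real planes. Its fibres are non-isotropic lines. If
$a\perp b$, then transport along a line through $a$ and $b$ defines
$P(a,b):E_{h(b)}\to E_{h(a)}$. This is smooth on $\{a\perp b\}$ and satisfies
\begin{equation}\label{phase}
P(e^{i\phi}a,e^{i\phi}b)=P(a,b).
\end{equation}
In the next two propositions, `bounded' means bounded in terms of the
charge~$k$.

\begin{prop}\label{one}
Let $\ell\subset\RP_5$ be any line, and suppose that $a\perp\ell$ and
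$c\perp\ell$. Then $b\mapsto P(a,b)P(b,c)$ is rational on~$\ell$, of bounded
degree.
\end{prop}
\begin{proof}
Suppose first that $\ell$ is isotropic, and fix $b_0\in\ell$. Then
$$P(a,b)P(b,c)=\bigl(P(a,b)P(b,b_0)\bigr)\bigl(P(b_0,b)P(b,c)\bigr).$$
Each factor is computed within a fixed isotropic plane, so
Proposition~\ref{monad} applies.

Now suppose that $\ell$ is not isotropic. Then $\ell^\perp$ is symplectic and,
by passing to a limit, we may assume that $\Omega(a,c)\neq0$. Choose a basis
$e_0,\dots,e_3$ of $\{a,c\}^\perp$ such that $e_0,e_3$ span~$\ell$, with
$\Omega(e_0,e_3)=\Omega(e_2,e_1)=1$ and $e_1,e_2\perp\ell$. Put
$$b=e_0+ue_1+we_2+(2z-uw)e_3,\quad\mbox{so that}\enskip
\Omega(b,db)=2(dz-u\,dw).$$
The integral lines of $X_1$ and $X_2$ become affinely parametrised isotropic
lines. By the first case and Lemma~\ref{heisenberg}, our function is rational
in $(u,w,z)$ of bounded degree. It remains to set $u=w=0$.
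\end{proof}

\begin{prop}\label{two}
Let $\ell$ and $\ell'$ be lines that are paired non-degenerately by~$\Omega$,
and suppose that $a\perp\ell$ and $c\perp\ell'$. For $b\in\ell$, let $b'$ be
the point of $\ell'$ with $b\perp b'$. Then
$$b\mapsto P(a,b)P(b,b')P(b',c)$$
is rational on~$\ell$, of bounded degree.
\end{prop}
\begin{proof}
Choose dual bases $e_0,e_1$ of $\ell$ and $f_0,f_1$ of~$\ell'$. The
four-dimensional spaces $\ell'^\perp$ and $\ell^\perp$ are also paired
non-degenerately. So there are $e_2\in\ell'^\perp\cap a^\perp$ and
$f_2\in\ell^\perp\cap c^\perp$ with $\Omega(e_2,f_2)=1$. Consider the larger
family of orthogonal pairs
$$b=e_0+we_1+ze_2,\qquad b'=(uw-z)f_0-uf_1+f_2.$$
Along $X_1$ the point $b$ is fixed and $b'$ moves on a line. Along $X_2$ the
point $b'$ is fixed and $b$ moves on a line. By Proposition~\ref{one} and
Lemma~\ref{heisenberg}, the product $P(a,b)P(b,b')P(b',c)$ is rational in
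$(u,w,z)$ of bounded degree. Now set $z=0$ and let $u\to\infty$.
\end{proof}

To return to $\CP_2$ we must control transport into the fibres of~$h$. Let
$\hat y,c\in\C^3$ be non-zero and orthogonal for the Hermitian form, and set
$$f(\vartheta)=P(e^{i\vartheta}\hat y,c):E_{h(c)}\to E_{h(\hat y)}.$$
This is transport along the meridians of a complex projective line. Fix a
Hermitian metric on $E$ and let $\kappa$ be the supremum of
$\|f^{-1}df/d\vartheta\|$ over all choices. It is finite by compactness. If
$\nabla$ is unitary, then $\kappa$ is bounded by a constant times the supremum
norm of the curvature, by the usual formula for the variation of parallel
transport. {From} now on, `bounded' means bounded in terms of $r$, $k$,
and~$\kappa$.

\begin{prop}\label{fibre}
The function $b'\mapsto P(b',c)$ is rational, of bounded degree, on the fibre
of $h$ through~$\hat y$.
\end{prop}
\begin{proof}
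By (\ref{phase}),
$$f(\vartheta)^{-1}f(\vartheta+\phi)
=P(c,e^{i\vartheta}\hat y)P(e^{i\vartheta}\hat y,e^{-i\phi}c).$$
Both $c$ and $e^{-i\phi}c$ are orthogonal to the whole fibre. By
Proposition~\ref{one}, the right hand side is rational in
$\lambda=e^{2i\vartheta}$ of bounded degree. Apply Lemma~\ref{circle}.
\end{proof}

For $x$ and $y$ at distance less than $\pi/2$, in $\CP_2$ or in any~$M$, write
$P(x,y)$ for transport along the shortest geodesic.
\begin{prop}\label{fan}
Let $\gamma$ be a unit speed geodesic in $\CP_2$ with $\gamma(0)=p$, and let
$y$ be at distance less than $\pi/4$ from~$p$. For $|t|<\pi/4$, the product
$P(p,\gamma(t))P(\gamma(t),y)$ is a rational function of $\tan t$, of bounded
degree.
\end{prop}
\begin{proof}
Lift $\gamma$ to an isotropic line $\ell$, on which $\tan t$ is an affine
parameter. Let $a\in\ell$ lie over $p$ and let $\ell'=h^{-1}(y)$. For generic
$y$ these lines are paired non-degenerately, and by passing to a limit we may
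assume this. Choose $c$ Hermitian orthogonal to~$y$. If $b\in\ell$ lies over
$\gamma(t)$, then
$$P(p,\gamma(t))P(\gamma(t),y)=\bigl(P(a,b)P(b,b')P(b',c)\bigr)P(b',c)^{-1}.$$
Since $b\mapsto b'$ is a projective transformation, Propositions~\ref{two}
and~\ref{fibre} give the result.
\end{proof}

\section{Holonomy around triangles}
Now let $\nabla$ be transparent on any of our spaces~$M$. If $M\neq\RP_n$, take
the supremum defining $\kappa$ over all complex planes. Bounds may now depend
also on~$M$.

The affine chart $U_p$ consists of the points at distance less than $\pi/2$
from~$p$. For a unit vector~$v$, the point $\exp_p(tv)$ has coordinate
$(\tan t)v\in T_pM$. These are the usual inhomogeneous coordinates, and they
extend to birational coordinates on~$M_\C$. In the radial gauge at $p$,
transport from $y$ to $x$ is given by
$$T_p(x,y)=P(p,x)P(x,y)P(y,p)\in\mathrm{GL}(E_p).$$
For $\RP_n$ this is defined on all of $U_p\times U_p$. Otherwise we must omit
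the pairs at distance~$\pi/2$, which have codimension at least two. In either
case the domain is connected.

\begin{prop}\label{triangle}
The function $T_p$ is rational of bounded degree and is regular on its domain.
The same is true of the connection form $A_p$ in the radial gauge and, for
$q\in U_p$, of the transformation between the radial gauges at $p$ and~$q$. For
$\RP_n$ the bounds do not involve~$\kappa$.
\end{prop}
\begin{proof}
Any two vectors in $T_pM$ are tangent to a real plane if $M=\RP_n$, and to a
complex plane otherwise. To see this, move the first to a real multiple of
$(1,0,\dots,0)$. Its stabiliser moves the second to $(s,t,0,\dots,0)$ with $t$
real. In the quaternionic and octonionic cases, an automorphism of the algebra
then makes $s$ complex.

Let $B\subset U_p$ be a cube centred at $p$, of a fixed size, within distance
$\pi/4$ of~$p$. Fix $y\in B$. By Proposition~\ref{monad} or
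Proposition~\ref{fan}, the function $T_p(\,\cdot\,,y)$ is rational of bounded
degree on every line through the origin. By (b) it is rational on~$B$. Since
$T_p(x,y)=T_p(y,x)^{-1}$, the same holds in the other variable. By (a), $T_p$
is rational of bounded degree on $B\times B$. Being smooth, it is regular
there.

The connection form and the change of gauge are
\begin{equation}\label{gauge}
A_p=d_yT_p(x,y)|_{y=x}\qquad\mbox{and}\qquad
P(p,x)P(x,q)=T_p(x,q)P(p,q).
\end{equation}
Hence the radial gauges over sufficiently small balls form a real-analytic
atlas for~$E$, in which $\nabla$ is real-analytic. It follows that $T_p$ is
real-analytic on its connected domain. It is therefore rational and regular
there, and (\ref{gauge}) gives the remaining assertions.
\end{proof}

\section{The twistor correspondence}
We first check the properties of $Y$ claimed in the introduction. The group $G$
is of adjoint type and $K$ is the full fixed group of its involution. So the
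results of Kostant and Rallis~\cite{KR} give the following. Non-null vectors in
$\m_x$ are semisimple and regular. The regular null vectors are dense in the
null cone. Regular vectors with the same squared length are conjugate under the
stabiliser of $x$ in~$G_\C$. The dimensions of the centralisers of $v\in\m_x$
in $\mathfrak{k}_x$ and in $\m_x$ differ by a constant. In particular, the
irregular directions have codimension at least two.

\begin{prop}\label{geodesics}
The set $Y$ is a smooth Zariski open subset of~$\bar Y$. The map $\mu:\cP\to Y$
is a submersion whose fibres are connected curves, tangent to the geodesic
spray.
\end{prop}
\begin{proof}
We work at the base point $o\in M$. The derivative of
$\cP\to\mathbb{P}(\g_\C)$ at $(o,[v])$ sends $(X,w)\in\m_o\oplus\m_o/\C v$ to
$[X,v]+w$ modulo~$v$. Since $[X,v]\in\mathfrak{k}_o$ and $v$ is regular, the
kernel is spanned by the geodesic spray. By the conjugacy statement above, the
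fibre over $[v]$ is the orbit of $o$ under the centraliser $Z(v)\subset G_\C$.
If $v$ is not null, then $Z(v)$ is the centraliser of a torus and is connected.

For the null case, take a real plane $\Pi$ through~$o$. Its transvections
generate a copy of $\mathfrak{so}(3)$, with complexification
$\mathfrak{s}\cong\mathfrak{sl}(2,\C)$. A real unit vector in $\m_o$ acts on
$\g_\C$ with eigenvalues among $0,\pm i,\pm2i$, and on $\mathfrak{s}$ with
eigenvalues $0,\pm i$. So the irreducible $\mathfrak{s}$-summands of $\g_\C$
have odd dimension, and all non-zero elements of $\mathfrak{s}$ have
centralisers of the same dimension. The null vectors in $T_o\Pi\otimes\C$ are
therefore regular, and we may take $v$ to be one of them.

The group $Z(v)$ is then the product of a connected unipotent group and the
centraliser of $\mathfrak{s}$~\cite[\S3.7]{CM}. The latter is the
complexification of the centraliser of $\mathfrak{so}(3)$ in~$G$. By the
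non-null case, an element of this compact group preserves every geodesic
in~$\Pi$, so it fixes~$o$. Hence the orbit $Z(v)\cdot o$ is connected.

Finally, a small transversal to the fibres maps injectively into the normal
variety~$\bar Y$, which has the same dimension. Such a map is an open
embedding.
\end{proof}

For a non-empty Zariski open set $\cU\subset M_\C$, write
$Y(\cU)=\mu(\cP|_\cU)$. This is Zariski open, and
\begin{equation}\label{big}
Y\setminus Y(\cU)\mbox{ has codimension at least two.}
\end{equation}
Otherwise, the inverse image of some divisor in $Y$ would have a component of
the form $\cP|_S$, for a hypersurface $S\subset M_\C$. This component would be
a union of fibres of~$\mu$, whereas a geodesic transverse to $S$ leaves~$S$.

\begin{proof}[Proof of Theorem~\ref{main}]
\emph{From connections to sheaves.} Fix $p\in M$. By
Proposition~\ref{triangle}, $A_p$ is regular on a Zariski open set
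$\cU_p\subset M_\C$ containing~$U_p$. It defines a connection along the fibres
of $\mu$ on the trivial bundle over $\cP|_{\cU_p}$. We claim that this bundle
descends to $Y(\cU_p)$.

Let $\mathcal{R}$ be the fibre product of $\cP|_{\cU_p}$ with itself over~$Y$.
Its points are geodesics with two marked points $x,y\in\cU_p$. By
Proposition~\ref{geodesics} it is smooth and irreducible, as are its fibres
over $Y(\cU_p)$. Real geodesics with real marked points form a maximal totally
real submanifold. So $T_p(x,y)$ is a rational function on $\mathcal{R}$ that
satisfies the equation of parallel transport in $x$ and the dual equation
in~$y$.

These equations are linear with regular coefficients. The polar divisor of
$T_p$ must therefore be tangent to both geodesic directions, since a transverse
derivative raises the order of a pole. So the polar divisor is a union of
fibres of $\mathcal{R}\to Y$. If non-empty, it meets the diagonal $x=y$. But
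parallel transport along short complex geodesics is holomorphic on a connected
neighbourhood of the diagonal. It agrees with $T_p$ near real points and hence
on all of this neighbourhood. Thus $T_p$ has no poles on~$\mathcal{R}$.

By (\ref{collinear}), $T_p$ is a descent datum for the smooth surjection
$\cP|_{\cU_p}\to Y(\cU_p)$. It defines an algebraic vector bundle $\cF_p$
on~$Y(\cU_p)$, as claimed. By (\ref{big}), this bundle has a unique reflexive
extension to~$Y$.

Let $p$ range over a small ball, so that the charts $U_p$ cover~$M$. The
changes of radial gauge are rational and intertwine the connections. They
descend to isomorphisms $\cF_q\cong\cF_p$ over sets of the form~$Y(\cU)$. By
(\ref{big}) these identify the reflexive extensions with a single sheaf~$\cF$.
For $x\in U_p$ we have $Y_x\subset Y(\cU_p)$, so $\cF$ is locally free along
$Y_x$ and restricts there to $Y_x\times E_x$. A parallel homomorphism is
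constant in radial gauge, so it descends as well.

\smallskip
\emph{From sheaves to connections.} Given $\cF$, let $W\subset\cP$ be the
inverse image of the set on which it is locally free. The complement of $W$ in
$\mathbb{P}(TM_\C)$ has codimension at least two in each real fibre, and hence
in each fibre over a Zariski neighbourhood of~$M$. We claim that each
$x_0\in M$ has a Zariski neighbourhood $S$ such that $\mu^*\cF$ is trivial
on~$W|_S$.

Extend $\mu^*\cF$ from $W$ to a reflexive sheaf $\mathcal{H}$ on
$\mathbb{P}(TM_\C)$. Over a dense Zariski open subset of $M_\C$ this sheaf is
flat and has reflexive restrictions to the fibres. That subset contains a real
point. On the fibre over it, $\mathcal{H}$ is trivial outside codimension two
and hence trivial. Since $H^1(\mathcal{O})=0$ on projective space, cohomology
and base change gives a frame $s$ of $\mathcal{H}$ over some non-empty Zariski
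open set $S_0\subset M_\C$.

Choose a section $z$ of $W$ near~$x_0$. Multiply $s$ by a matrix of rational
functions on $M_\C$, shrinking~$S_0$, so that $z^*s$ is a regular frame
near~$x_0$. Suppose that $s$ had a pole at a point of~$W_{x_0}$. Then $s$ would
be unbounded along a curve germ $(\C,0)\to W$ through that point, lying over
$S_0$ for $t\neq0$. Pull back the family $W\to M_\C$ by the projection of this
curve. On the resulting family, $s$ has a pole of some order $j>0$ along the
fibre $t=0$. So $t^js$ restricts to a non-zero set of sections of the trivial
bundle on~$W_{x_0}$, all vanishing at~$z(x_0)$. This is impossible, since by
Hartogs' theorem such sections are constant.

The same argument applies to the dual frame. The polar divisors in $W$ of $s$
and of its dual lie over the complement of~$S_0$, so they are pulled back
from~$M_\C$. We have just seen that they miss~$W_{x_0}$. This proves the claim.

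Two such frames differ by a matrix that is constant on the fibres of~$W$. Hence
the spaces $E_x=H^0(Y_x,\cF)$ form a real-analytic bundle on~$M$. Being a
pull-back, $\mu^*\cF$ has a natural connection along the fibres of~$\mu$. The
derivative of $s$ along the geodesic spray is $sA(x,v)$, where $A$ is
homogeneous of degree one in $v$ and regular outside codimension two. So $A$ is
linear in $v$ and defines a connection on~$E$, as in the usual Ward transform.
The parallel sections along a real geodesic $\gamma$ are given by the elements
of the fibre~$\cF_\gamma$. They are periodic, so this connection is
transparent. Homomorphisms of sheaves evidently give parallel homomorphisms.

\smallskip
\emph{The constructions are mutually inverse.} Starting with a connection, we
may take the frames $s$ to be the radial gauges, and we recover~$A_p$. Starting
with a sheaf, take a frame $s$ near~$p$. In this frame
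$P(x,p)=s(x,\gamma)^{-1}s(p,\gamma)$, where $\gamma$ is the geodesic through
$p$ and~$x$. This is rational in~$x$. So $s$ differs rationally from the radial
gauge, and $\cF_p$ is naturally isomorphic to $\cF$ on the locally free locus
in some~$Y(\cU)$. By (\ref{big}) and reflexivity, the isomorphism extends
to~$Y$.
\end{proof}

Since the correspondence is functorial, it also classifies unitary connections.
A parallel Hermitian metric on $E$ is the same as an isomorphism from $\cF$ to
its conjugate dual, covering the real structure of~$Y$, that is Hermitian and
positive definite at real geodesics.

\section{Killing tensors span}
\begin{proof}[Proof of Theorem~\ref{span}]
Along a closed geodesic $\gamma$, the section
$\sigma(\dot\gamma,\dots,\dot\gamma)$ is parallel and periodic. If such
sections span the fibre, then the holonomy is trivial.

Conversely, let $\nabla$ be transparent and extend $\cF$ to a coherent sheaf on
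the projective variety~$\bar Y$. The pull-back of $\mathcal{O}(1)$ from
$\mathbb{P}(\g_\C)$ is ample, so $\cF(m)$ is generated by its global sections
for large~$m$. Pull back such a section by~$\mu$. In each radial gauge it is a
function of $(x,v)$, homogeneous of degree $m$ in $v$ and regular outside
codimension two. It is therefore a polynomial in $v$ with coefficients regular
on~$\cU_p$. These polynomials define a smooth section $\sigma$ of
$\bigodot^m\!\Lambda^1\otimes E$. The velocity of a geodesic is constant as an
element of~$\g$, so $\sigma(\dot\gamma,\dots,\dot\gamma)$ is a fixed element
of~$\cF_\gamma$. Thus $\sigma$ is a Killing tensor, and global generation gives
the required spanning.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{finite}]
Rationality and the degree bounds follow from Proposition~\ref{triangle} and
the estimate for~$\kappa$ in \S\ref{complex}. If two transparent connections
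are gauge equivalent near~$p$, then their rational forms $A_p$ coincide. So do
the bundles $\cF_p$ and hence, by (\ref{big}), the sheaves~$\cF$.
\end{proof}

\section{Examples}\label{examples}
The simplest connections are those of charge zero. These include all
transparent connections on line bundles, so the following recovers the Abelian
results of~\cite{GG,Mi} for these two spaces.
\begin{prop}
A transparent connection of charge zero on $\RP_n$ is trivial. On $\CP_n$ it is
a direct sum of even powers of the Hopf line bundle, with their standard
connections.
\end{prop}
\begin{proof}
By Proposition~\ref{monad}, the curvature vanishes on each real plane. On
$\RP_n$ the connection is then flat, and a line generates the fundamental
group. On $\CP_n$ the curvature vanishes on all $2$-planes isotropic for the
K\"ahler form~$J$. It therefore has the form $J\otimes\Theta$, which is to say
that $\nabla$ is symplectically flat in the sense of~\cite{ES}. By the Bianchi
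identity, $\Theta$ is parallel. A closed geodesic bounds half of a complex
line, of area~$\pi/2$, so transparency says that $\exp(\pi\Theta/2)=1$. Thus
$\Theta$ is diagonalisable with eigenvalues in~$4i\mathbb{Z}$. Each eigenbundle
becomes flat, and hence trivial, when twisted by an even power of the Hopf
bundle.
\end{proof}

There are other examples on every~$M$. Let $\tau$ be the $1$-form with values
in $\operatorname{End}\g_\C$ that sends $v\in T_xM\subset\g$ to
$\operatorname{ad}v$. On the trivial bundle with fibre $\g_\C$, consider
$$\nabla^{(j)}=d-2j\tau,\qquad j\in\mathbb{Z}.$$
The holonomy around a geodesic with unit velocity $v$ is
$\exp(2\pi j\operatorname{ad}v)=1$. The Cartan involution at $x$, viewed as a
function of~$x$, is a parallel frame for~$\nabla^{(1)}$. Hence
$d\tau=2\tau\wedge\tau$, and $\nabla^{(j)}$ has curvature
$4j(j-1)\tau\wedge\tau$. For $j\neq0,1$ this is non-zero on real planes, so the
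charge is positive.

Finally, the spheres must be excluded from our theorems. Let $\alpha$ be a real
$1$-form on $S^n$, where $n\geq2$, that changes sign under the antipodal map.
Its integral over every great circle vanishes, so $d+i\alpha$ is transparent.
Choose $\alpha$ to be supported in two small antipodal caps, with
$\int\alpha\notin2\pi\mathbb{Z}$ along some chord of one cap.

On the complement of the caps, a coupled Killing tensor $\sigma$ is an ordinary
one. It is therefore the restriction of an ordinary Killing tensor $\sigma_0$
on~$S^n$. When a geodesic crosses a cap, the value of $\sigma_0$ is unchanged,
while that of $\sigma$ is multiplied by $\exp(-i\int\alpha)$. So $\sigma_0$
vanishes on an open set of geodesics and, being real-analytic, it vanishes
identically. Every geodesic leaves the caps, so $\sigma=0$. This transparent
connection has no non-zero Killing tensors at all. We do not address the
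classification on $S^n$ for $n\geq3$.

\end{document}
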